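\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\law}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Random combinatorial structures:\\ lattice animals above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that site animals, bond animals and trees in~$\ZZ^d$ belong to the
convergent case of the theory of random combinatorial structures for every
$d\ge5$. Their generating function is finite at its radius of convergence,
and its normalized coefficients are subexponential. A random collection of
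animals of total size~$n$ therefore consists of one giant animal, of size
$n-O(1)$ in probability, and of asymptotically independent numbers of small
ones. No asymptotic formula for the number of animals is assumed, and the
results extend below the upper critical dimension. For the entropic
exponent~$\theta$, if it exists, we obtain $\theta\ge4(d-1)/(3d)$ whenever
$d\ge4$. Outside the range of the lace expansion, the previous bound was
Madras's $\theta\ge(d-1)/d$, which falls short of the threshold $\theta=1$
in every dimension.
\end{abstract}

\section{Introduction}

Let $C^{(n)}=(C_1^{(n)},\dots,C_n^{(n)})$ count the components of each size
in a random structure of total size~$n$. In many models there are
independent random variables $Z=(Z_j,\,j\ge1)$ such that
\begin{equation}\label{CR}
\law(C^{(n)})=\law\bigl((Z_1,\dots,Z_n)\bigm|T_n=n\bigr),
\qquad T_n:=\sum_{j=1}^njZ_j .
\end{equation}
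This is the Conditioning Relation; see Arratia, Barbour \& Tavar\'e~(2003).
If there are $m_j$ possible components of size~$j$, and if $\sum_jm_js^j$
has radius of convergence~$\rho$, then one can take $\ex Z_j$ to be of order
\[
u_j:=m_j\rho^j .
\]

When $u_j$ behaves like $j^{-\theta}$, there are three regimes. In the
expansive case, $\theta<1$, no component is of order~$n$. In the logarithmic
case, $\theta=1$, several are. The convergent case, $\theta>1$, was treated
by Barbour \& Granovsky~(2005), who showed that one component then takes up
all but a bounded part of the structure, the remainder being distributed
like~$Z$. For the classical choices of~$Z$, their regularity assumption can
be weakened to subexponentiality of~$(u_j)$: see Bell, Bender, Cameron \&
Richmond~(2000) and Stufler~(2018, 2020). The hypotheses of these theorems
are usually checked by means of an asymptotic formula for~$m_j$.

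No such formula is available when the components are clusters in space.
One source of~\eqref{CR} is the equilibrium of reversible coagulation and
fragmentation (Whittle, 1986), where $m_j$ counts the shapes that a cluster
of $j$ units can take. Abstract trees, which give the standard example of
the convergent case, describe branched clusters that are free to overlap
themselves. When this is forbidden, one is led to the animals and trees of
the lattice~$\ZZ^d$. Whether the equilibrium has a single giant cluster
then depends on which of the three regimes they belong to.

It is conjectured that $u_j\sim{\rm const}\cdot j^{-\theta}$ for lattice
animals and trees, with $\theta$ depending only on~$d$. The theory of Parisi
\& Sourlas~(1981) predicts $\theta=1$ for $d=2$ and $\theta=3/2$ for $d=3$,
with $\theta$ increasing to $5/2$ at the upper critical dimension $d=8$.
Brydges \& Imbrie~(2003) proved the first two values for a model of hard
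spheres in the continuum. On the lattice, the lace expansion gives mean
field behaviour, and hence convergence, in high dimensions (Hara \& Slade,
1990, 1992). For nearest neighbour bonds, Fitzner \& van der Hofstad~(2021)
reach $d\ge16$ for trees and $d\ge18$ for bond animals, and the method does
not apply below eight dimensions. Otherwise, the best bound of which we are
aware is that of Madras~(1995),
\begin{equation}\label{madras}
u_j=O(j^{-(d-1)/d}),
\end{equation}
which leaves all three regimes possible, whatever the value of~$d$.

Here we settle the question for all $d\ge5$. We prove that
$\sum_ju_j<\infty$, that $(u_j)$ is subexponential, and that the giant
component theorem of Barbour \& Granovsky holds. For $d=4$, we prove that
$\sum_{j\le n}u_j=O(\log n)$, which excludes the expansive case. Convergence
for $d=3$ and $d=4$ remains open, and our exponents are not the predicted
ones.

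Like~\eqref{madras}, our bounds come from sliding two animals together in
many ways. Madras joins animals of exactly equal sizes, so that the
junction can be recognized. To pass $\theta=1$ we let the sizes vary, and we
must then control how many junctions a single animal can have. We use only
junctions at which the two parts have disjoint shadows along a coordinate
axis. At such a \emph{hinge}, one part can be moved along that axis without
touching the other, so the hinges on a path make one coordinate into a
random walk. Two such walks, turned at right angles to each other, have a
large difference set. Thus an animal with many hinges on a path has parts
that can be joined in still more ways, and above four dimensions the gain is
a power. Random walks produced by symmetries were used by Madras~(1991) for
self-avoiding polygons, and Hammond~(2018) strengthened the joining argument
for polygons by showing that junctions are few. Our proof is indebted to
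both of these ideas.

\section{Results}

We treat three models together. A \emph{bond animal} is a finite connected
subgraph of the nearest neighbour lattice~$\ZZ^d$, and a \emph{tree} is a
bond animal without cycles; for both, the size is the number of edges. A
\emph{site animal}, or polycube, is a finite connected induced subgraph, and
its size is the number of vertices. We fix one model, call its members of
positive size animals, and write $|A|$ for the size of~$A$. Let $m_j$ be the
number of animals of size~$j$, up to translation. The letters $c$ and~$K$
denote positive constants that depend only on~$d$ and may change from line
to line.

Two animals can be \emph{concatenated}, by placing the lexicographically
first vertex of the second at the last vertex of the first; for site
animals, it is placed one step further along the first axis. It follows
(Klarner, 1967; Klein, 1981) that $0<\rho<1$ and that
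\begin{equation}\label{super}
m_im_j\le m_{i+j},\qquad u_j\le1,\qquad\lim_{j\to\infty}u_j^{1/j}=1 .
\end{equation}
We also use the ratio limit theorem of Madras~(1999, Theorem~2.2 and
Section~3.5), which states that
\begin{equation}\label{ratio}
\lim_{j\to\infty}u_{j+1}/u_j=1 .
\end{equation}
Our first theorem identifies the regime. Throughout, we write
\[
q:=\frac{d-4}{3d}.
\]

\begin{theorem}\label{conv}
If $d\ge4$, then
\[
\sum_{j=n}^{2n}u_j\le Kn^{-q},\qquad n\ge1 .
\]
Hence, for $d\ge5$, we have $U:=\sum_{j\ge1}u_j<\infty$ and
$\sum_{j\ge n}u_j\le Kn^{-q}$. For $d=4$, we have
$\sum_{j\le n}u_j=O(\log n)$.
\end{theorem}

\noindent In particular, if $u_j=j^{-\theta+o(1)}$, then
$\theta\ge1+q=4(d-1)/(3d)$.

Summability and~\eqref{ratio} do not by themselves yield a giant component,
because $u_n$ might be unusually small for some~$n$. The next theorem
supplies the regularity that is needed, at every~$n$.

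\begin{theorem}\label{subexp}
If $d\ge5$, then, for $1\le M\le n/2$,
\[
\sum_{j=M}^{n-M}u_ju_{n-j}\le K\bigl(M^{-q}+n^{-q}\log^4n\bigr)u_n .
\]
Hence $(u_j)$ is subexponential: it satisfies~\eqref{ratio}, and
$\sum_{j=1}^{n-1}u_ju_{n-j}\sim2Uu_n$.
\end{theorem}

We now consider the three classical structures having animals as their
components. They satisfy~\eqref{CR} with, respectively,
\begin{equation}\label{Z}
Z_j\sim{\rm Po}(\phi u_j),\qquad Z_j\sim{\rm NB}(m_j,\rho^j),\qquad
Z_j\sim{\rm Bi}\Bigl(m_j,\frac{\rho^j}{1+\rho^j}\Bigr).
\end{equation}
The first is the mass action equilibrium, in which each cluster has weight
$\phi>0$. The second is the uniform distribution on multisets of animals of
total size~$n$, and the third is that on sets; for these two, put $\phi=1$.
Let $Q_n$ be the law of the spectrum obtained from $(Z_1,\dots,Z_n)$ by
adding one component of size $n-T_n$, if this number is positive.

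\begin{theorem}\label{giant}
If $d\ge5$, then, for each of the structures in~\eqref{Z},
\[
\pr[T_n=n]\sim\phi u_n\qquad\text{and}\qquad
\lim_{n\to\infty}d_{TV}\bigl(\law(C^{(n)}),Q_n\bigr)=0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge5$, and let $n\to\infty$.

\noindent(a) If $Y_n$ is the size of the largest component and $X_n$ is the
number of components, then
\[
\law(n-Y_n,\,X_n)\to\law\Bigl(\sum_{j\ge1}jZ_j,\ 1+\sum_{j\ge1}Z_j\Bigr),
\]
and both sums are a.s.\ finite.

\noindent(b) The probability of there being only one component tends to
$\prod_{j\ge1}\pr[Z_j=0]$, which lies strictly between $0$ and~$1$.

\noindent(c) The proportion of animals of size~$n$ that are not
concatenations of smaller animals tends to $(1+U)^{-2}>0$.
\end{corollary}

\noindent{\bf Example.} Choose a forest of lattice trees with $n$ edges in
all, uniformly at random, each tree being taken up to translation. For
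$d\ge5$, the forest is a single tree with limiting probability
$\prod_j(1-\rho^j)^{m_j}>0$. Outside the largest tree, the numbers of copies
of the different trees~$A$ are asymptotically independent and geometric,
with ratios~$\rho^{|A|}$. Thus the description of forests of unlabelled
trees in Barbour \& Granovsky~(2005) survives the constraint of
self-avoidance, even in dimensions $5$, $6$ and~$7$, where that constraint
is expected to change the exponent.

\section{Proofs}

\subsection{Hinges and the basic lemma}

We assume from now on that $d\ge4$. All distances are $\ell^1$~distances.
We write $v[y]$ for the $y$th coordinate of~$v$, and $v[\alpha]$ for the list
of its coordinates in a set~$\alpha$. Once a coordinate~$y$ has been singled
out, we call it vertical and the others horizontal; $v[y]$ is then the
height of~$v$, and $p$ is the projection that deletes it. A \emph{frame} is
an ordered pair $f=(x,y)$ of distinct coordinates, and
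$\pi_f\colon\ZZ^d\to\ZZ^{d-2}$ deletes both of them. For finite non-empty
sets of vertices, define
\begin{equation}\label{D}
D(A,B):=\max_{f,g}\#\{\pi_f(a-gb):\ a\in A,\ b\in B\},
\end{equation}
where $g$ ranges over the permutations of the coordinates. The function~$D$
is symmetric and increasing in its arguments. It is unchanged if either
argument is translated or has its coordinates permuted.

We use the following consequence of the inequality of Loomis \&
Whitney~(1949):
\begin{quote}
(LW)\quad Any set of $r$ points in~$\ZZ^k$ has a projection onto some $l$ of
the coordinates that contains at least $r^{l/k}$ points, $1\le l\le k$.
\end{quote}

Take $y$ to be vertical. A vertical edge $e=vw$ of an animal~$G$ is a
\emph{$y$-hinge} if the following conditions hold.
\begin{itemize}
\item[(H1)] Removing $e$ disconnects~$G$. The two components are called the
\emph{sides} of~$e$.
\item[(H2)] Each of $v$ and~$w$ has exactly one other neighbour in~$G$,
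denoted by $v'$ and~$w'$.
\item[(H3)] If $a$ is on the side of~$v$ and $b$ is on the side of~$w$, then
$\dist(pa,pb)\ge2$, unless $(a,b)$ is one of $(v,w)$, $(v',w)$ and $(v,w')$.
\end{itemize}
Applying (H3) to $(v',w')$ shows that the edges $v'v$ and $ww'$ are
horizontal. It then follows from~(H3) that $v$ and~$w$ are the only vertices
of~$G$ over~$pv$, and that $v'$ is the only vertex over~$pv'$. Hence
distinct $y$-hinges have distinct projections, and $v'$ is not an end of any
$y$-hinge.

The \emph{weight} of a hinge with sides $S$ and~$S'$ is
$\omega(e):=1/D(S,S')$. If $|G|=n$, then one side has at least $n/(2d)$
vertices, so (LW) gives
\begin{equation}\label{crude}
\omega(e)\le Kn^{-(d-2)/d}.
\end{equation}

To \emph{flip} the hinge~$vw$, translate the side of~$w$ by $2(v-w)$. This
preserves the projection of every vertex, all distances within a side, and
the distances $1,2,2$ of the three exceptional pairs in~(H3). All other
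pairs remain at distance at least~$2$. The result is thus an animal of the
same model and size, which we identify with~$G$ as a graph. It has the same
$y$-hinges, because their definition involves only the graph and the
projections of its vertices.

Orient each $y$-hinge, and let its \emph{sign} be the change of height along
it. A flip reverses one sign, and leaves the displacement along every other
edge as it was. If there are $h$ $y$-hinges, the flips produce a
\emph{$y$-class} of $2^h$ animals. No two of these are translates of each
other: such a translation would have to be vertical, and each hinge, with
its orientation, can be recognized from the projections. The $y$-classes
partition the animals of size~$n$, taken up to translation. Therefore, if
$G$ is uniformly distributed, then \emph{given its $y$-class, the signs are
independent and uniform on $\{-1,1\}$}.

For a path~$P$ in~$G$, let $\Omega_y(P)$ be the total weight of the
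$y$-hinges on~$P$.

\begin{lemma}\label{basic}
Let $G$ be a uniformly distributed animal of size $n\ge2$.

\noindent(a) Conditional on any $y$-class, and for any path~$P$ in the graph
common to its members, $\ex\,\Omega_y(P)\le Kn^{-q}$.

\noindent(b) With probability at least $1-Kn^{-2}$, we have
$\Omega_y(P)\le Kn^{-q}\log^2n$ for all $y$ and~$P$.
\end{lemma}

\begin{proof}
We condition on the $y$-class throughout, so that the horizontal coordinates
are not random. Let $e_1,\dots,e_\ell$ be the $y$-hinges on~$P$, in order,
with $e_i$ traversed from $a_i$ to~$b_i$ and having sign~$\sigma_i$. Put
\[
\eta:=\frac{d-4}{d-1}.
\]

Fix $j$, and take intervals of integers $I\subset[1,j]$ and
$J\subset[j,\ell]$, having $r\ge1$ and $s\ge1$ elements. The points $a_i$,
$i\in I$, lie on one side of~$e_j$, and the points $b_k$, $k\in J$, lie on
the other. For $i<i'$ in~$I$ and $k<k'$ in~$J$, we have
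\begin{equation}\label{walks}
\begin{split}
(a_{i'}-a_i)[y]&=\sigma_i+\dots+\sigma_{i'-1}+{\rm const},\\
(b_{k'}-b_k)[y]&=\sigma_{k+1}+\dots+\sigma_{k'}+{\rm const},
\end{split}
\end{equation}
where the constants depend on the indices but are not random. The two lines
involve disjoint sets of signs. We first construct a random variable
$\Gamma(I,J)$, depending only on the signs that occur in~\eqref{walks}, such
that
\begin{equation}\label{Gamma}
\omega(e_j)\le\Gamma(I,J),\qquad
\ex\,\Gamma(I,J)\le K(rs)^{-1/2}\max(r,s)^{-\eta/2}.
\end{equation}

By symmetry, we may suppose that $r\ge s$. For a set~$\alpha$ of $d-4$
horizontal coordinates, call $i\in I$ \emph{$\alpha$-crowded} if
$a_{i'}[\alpha]=a_i[\alpha]$ for more than $2r^{1-\eta}$ indices $i'\in I$.
If $d=4$, no index is crowded. If $d\ge5$, consider the indices that are
$\alpha$-crowded for every~$\alpha$. Their points $pa_i$ are distinct, and
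have at most $r^\eta/2$ images under each projection onto $d-4$ coordinates.
By~(LW), there are at most $2^{-1/\eta}r\le r/2$ such indices. In either
case, we can choose~$\alpha$ so that the set~$I'$ of indices that are not
$\alpha$-crowded has at least $cr$ elements.

Choose a horizontal coordinate $z\notin\alpha$. Let $g$ exchange $y$
and~$z$, and let $f$ be a frame such that $\pi_f$ retains $y$, $z$
and~$\alpha$. Define
\[
\xi_{ik}:=\pi_f(a_i-gb_k),\qquad i\in I',\ k\in J,
\]
and let $\Gamma(I,J)$ be the proportion of quadruples $(i,k,i',k')$ for
which $\xi_{ik}=\xi_{i'k'}$. By the Cauchy--Schwarz inequality, the
$\xi_{ik}$ take at least $1/\Gamma(I,J)$ different values, and this gives
the first part of~\eqref{Gamma}. Now $\xi_{ik}=\xi_{i'k'}$ means that
\begin{gather*}
(a_i-a_{i'})[y]=(b_k-b_{k'})[z],\qquad(b_k-b_{k'})[y]=(a_i-a_{i'})[z],\\
(a_i-a_{i'})[\alpha]=(b_k-b_{k'})[\alpha].
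\end{gather*}
A sum of $t$ independent signs takes any given value with probability at
most $(1+t)^{-1/2}$. By~\eqref{walks}, the first two equations therefore
hold together with probability at most
\[
(1+|i-i'|)^{-1/2}(1+|k-k'|)^{-1/2}.
\]
The third equation is not random, and for given $i$, $k$ and~$k'$ it has at
most $2r^{1-\eta}$ solutions $i'\in I'$. Since
$\sum_{t\in F}(1+|t|)^{-1/2}\le4\sqrt{\#F}$ for any finite $F\subset\ZZ$, it
follows that
\[
\ex\,\Gamma(I,J)\le\frac{4\sqrt s\cdot4\sqrt{2r^{1-\eta}}}{s\,\#I'},
\]
which proves~\eqref{Gamma}.

For~(a), take $I=[1,j]$ and $J=[j,\ell]$, and sum over~$j$. Because
$\sum_{j=1}^\ell\{j(\ell+1-j)\}^{-1/2}$ is bounded, we obtain
$\ex\,\Omega_y(P)\le K\ell^{-\eta/2}$. Together with~\eqref{crude}, this
gives
\begin{equation}\label{minimum}
\ex\,\Omega_y(P)\le K\min\{\ell n^{-(d-2)/d},\ \ell^{-\eta/2}\}\le Kn^{-q}.
\end{equation}
Here, the minimum has been bounded by the geometric mean with weights
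$\eta/(2+\eta)$ and $2/(2+\eta)$, and
\[
\frac{d-2}{d}\cdot\frac{\eta}{2+\eta}=\frac{d-2}{d}\cdot\frac{d-4}{3d-6}=q .
\]

For~(b), let $L:=\lceil5\log_2n\rceil$. By~\eqref{crude}, the hinges with
$\min(j,\ell+1-j)<L$ have total weight at most $KLn^{-q}$. For any
other~$j$, choose $L$ disjoint intervals $I_t\subset[1,j]$ with
$\lfloor j/L\rfloor$ elements each, and $L$ disjoint intervals
$J_t\subset[j,\ell]$ with $\lfloor(\ell+1-j)/L\rfloor$ elements each. The
variables $\Gamma(I_t,J_t)$, $1\le t\le L$, are independent, and each exceeds
twice its mean with probability at most~$1/2$. Hence, except on an event of
probability at most~$2^{-L}$,
\[
\omega(e_j)\le KL^{3/2}\{j(\ell+1-j)\}^{-1/2}\ell^{-\eta/2}.
\]
The hinges on a path are determined by its ends, so there are at most $Kn^3$
exceptional events for each~$y$. If none of them occurs, the calculation
in~\eqref{minimum} gives $\Omega_y(P)\le KL^{3/2}n^{-q}$ for every~$P$.
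\end{proof}

\subsection{Proof of Theorem~\ref{conv}}

We begin by describing how two animals $A$ and~$B$ are joined. Fix a frame
$f=(x,y)$, with $y$ vertical, and let $\mathbf e_x$ be the unit vector in
direction~$x$. Suppose that $B$ is placed so that
\begin{equation}\label{contact}
\dist(pA,pB)=4,\qquad
\dist\bigl(pA,\,p(B+t\mathbf e_x)\bigr)\ge5\quad\text{for all }t\ge1 .
\end{equation}
Choose a lattice path $z_0,\dots,z_4$ in~$\ZZ^{d-1}$ from $pA$ to~$pB$. Then
$z_i$ is at distance~$i$ from~$pA$ and at distance $4-i$ from~$pB$. Let
$v_0$ be a vertex of~$A$ over~$z_0$, and let $v_5$ be the highest vertex
of~$B$ over~$z_4$. Translate $B$ vertically so that $v_5$ is one unit higher
than~$v_0$. Place $v_1,v_2$ over $z_1,z_2$ at the height of~$v_0$, and
$v_3,v_4$ over $z_2,z_3$ at the height of~$v_5$. Let $G$ be the union
of~$A$, $B$ and the path $v_0\dots v_5$; for site animals, take the graph
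induced on the same vertices.

Then $G$ is an animal of size $|A|+|B|+\kappa$, where $\kappa=4$ for site
animals and $\kappa=5$ otherwise. The distances of the~$z_i$ from $pA$
and~$pB$ show that $v_2v_3$ is a $y$-hinge. Its sides have vertex sets
$A\cup\{v_1,v_2\}$ and $B\cup\{v_3,v_4\}$, and sizes $|A|+2$ and $|B|+2$. An
edge of an animal that can be obtained as $v_2v_3$ in this way is called an
\emph{$f$-graft}, with \emph{stock}~$A$ and \emph{scion}~$B$. The edge
determines both $A$ and~$B$, since $v_3$ is its upper end. Let $W_f(j)$ be
the total weight of the $f$-grafts in~$G$ whose scion has size~$j$, and
write $\ex_n$ for expectation when $G$ is uniform of size~$n$.

\begin{lemma}\label{join}
If $i,j\ge1$ and $n=i+j+\kappa$, then
\[
u_iu_j\le Ku_n\sum_f\ex_nW_f(j).
\]
\end{lemma}

\begin{proof}
Given $A$ and~$B$ of sizes $i$ and~$j$, choose $f$ and~$g$ attaining the
maximum in~\eqref{D}. There are $D(A,B)$ translations of~$gB$ in the $d-2$
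coordinates retained by~$\pi_f$ that make $\pi_fgB$ meet~$\pi_fA$. After any
one of them, some translation in direction~$x$ makes $pgB$ meet~$pA$. The
largest translation in direction~$x$ for which their distance is at most~$4$
then satisfies~\eqref{contact}. We thus obtain $D(A,B)$ pairs $(G,e)$,
distinct up to translation, in which $e$ is an $f$-graft with stock~$A$ and
scion~$gB$.

Every vertex of a side of~$e$ is within distance~$2$ of the corresponding
stock or scion, so that $\omega(e)\ge9^{-d}/D(A,B)$. These pairs therefore
have total weight at least~$9^{-d}$. Each triple $(f,G,e)$ arises from at
most $d!$ pairs $(A,B)$, and hence
\[
m_n\sum_f\ex_nW_f(j)\ge9^{-d}m_im_j/d!\,.
\]
The lemma follows on multiplying by~$\rho^n$.
\end{proof}

Call a hinge in an animal of size~$n$ \emph{balanced} if both of its sides
have size greater than~$n/3$. The balanced $y$-hinges lie on one path. To
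see this, contract all edges that are not $y$-hinges, to obtain a tree. If
the smallest subtree containing the balanced hinges had three leaves, there
would be three disjoint sides, each of size greater than~$n/3$. The path can
be chosen to depend only on the $y$-class, and so, by Lemma~\ref{basic}(a),
the balanced $y$-hinges have expected total weight at most $Kn^{-q}$.
Lemma~\ref{join} now gives
\begin{equation}\label{balanced}
\sum_{\substack{i+j=n-\kappa\\ i,j>n/3}}u_iu_j\le Kn^{-q}u_n .
\end{equation}

Put $V(N):=\sum_{N\le j\le3N/2}u_j$, and let $N>2\kappa$. If $i$ and~$j$ lie
in $[N,3N/2]$, then $n=i+j+\kappa$ lies in $[N',3N'/2]$, where
$N':=2N+\kappa$, and both $i$ and~$j$ exceed~$n/3$. Summing~\eqref{balanced}
over these~$n$, we find a constant~$K_0$ such that
\[
V(N)^2\le K_0N^{-q}V(2N+\kappa).
\]
Define $N_0:=N$, $N_{k+1}:=2N_k+\kappa$ and $R_k:=N_k^qV(N_k)/K_0$. Then
$R_{k+1}\ge R_k^2$, so that $R_0\le R_k^{2^{-k}}$ for all~$k$. But
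$N_k=O(2^k)$, and $u_j\le1$ implies that $R_k=O(N_k^{1+q})$. Letting
$k\to\infty$ shows that $R_0\le1$; that is, $V(N)\le K_0N^{-q}$. For
large~$n$, two intervals $[N,3N/2]$ with $N\ge n$ cover $[n,2n]$, which
proves the first assertion. The others follow by summing over dyadic
intervals. \qed

\begin{remark}
The argument also applies to interacting animals. Give an animal the weight
$\beta^a\gamma^b$, where $\beta,\gamma>0$, and where $a$ and~$b$ count the
lattice edges outside it that have two ends and one end in it, respectively.
Flips and permutations of coordinates preserve this weight, and under
grafting it is multiplicative up to a bounded factor. The last step of the
proof needs only $u_j\le e^{o(j)}$, which holds by the definition of~$\rho$.
Hence Theorem~\ref{conv} is true for the weighted counts, with constants
depending on $\beta$ and~$\gamma$. Up to a factor exponential in the size,
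these weights include those of the clusters of bond percolation.
\end{remark}

\subsection{Proof of Theorem~\ref{subexp}}

Grafts with small scions need not lie on one path. To control them, we
remove many scions at once. This loses a factor $1/u_n$, but the loss is
shared among all the scions, so that a weak lower bound on~$u_n$ is enough.
The bound that we use is due to Janse van Rensburg~(1992) for trees and to
Bui~(2022) for polyominoes; we give the argument so as to cover all three
models.

\begin{lemma}\label{lower}
For $n\ge2$, we have $u_n\ge\exp(-K\log^2n)$.
\end{lemma}

\begin{proof}
The units that make up the size of an animal, whether edges or vertices,
form a connected graph with degrees at most~$4d$. Cutting a suitable edge of
a spanning tree of this graph splits an animal of size $j\ge2$ into two
animals, each of size at least $(j-1)/(4d)\ge j/(8d)$.

Start with an animal of size~$2n$ and two empty boxes, each of capacity~$n$.
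Split the animal in two. At least one of the pieces fits into one of the
boxes, since the total size equals the total free space. Put it there, and
repeat with the other piece, until a piece of size~$1$ is left to fill the
last space. This divides the animal into at most $K\log n$ pieces, forming
two groups of total size~$n$. The sizes, groups and relative positions of
the pieces can be chosen in at most $\exp(K\log^2n)$ ways, and then,
by~\eqref{super}, their shapes in at most $m_n^2$ ways. Hence
$\log u_n\ge\frac12\log u_{2n}-K\log^2n$. Iterate this inequality, noting
that $2^{-k}\log u_{2^kn}\to0$ by~\eqref{super}.
\end{proof}

Now let $d\ge5$ and $N:=n+\kappa$, and let $G$ be uniform of size~$N$. Fix a
frame $f=(x,y)$. Let $\mathcal F$ be the set of $f$-grafts of~$G$ whose
scions have sizes in $[M,n/2]$, and let $W$ be their total weight. We have
$u_N\le Ku_n$ by~\eqref{ratio}. In view of Lemma~\ref{join} and the symmetry
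between $j$ and $n-j$, the inequality of the theorem will thus follow from
\begin{equation}\label{goal}
\ex_NW\le K\bigl(M^{-q}+n^{-q}\log^4n\bigr).
\end{equation}

For $e\in\mathcal F$, let $S_e$ be the side containing the scion, and let
$S'_e$ be the other side, so that $|S_e|\le|S'_e|$. Any two of the
sets~$S_e$ are nested or disjoint. Indeed, the only other possibility for
distinct $e$ and~$\tilde e$ is that $S'_e$ and $S'_{\tilde e}$ are disjoint,
and this would give
$|S'_e|<|S_{\tilde e}|\le|S'_{\tilde e}|<|S_e|$. For $k\ge1$, define
\[
\Sigma_k:=\sum\omega(e_1)\cdots\omega(e_k),
\]
the sum being over all ordered $k$-tuples from~$\mathcal F$ for which the
sets~$S_{e_i}$ are pairwise disjoint. We bound $\Sigma_k$ first from below
and then from above.

Let $E$ be the event in Lemma~\ref{basic}(b), and let
$\delta:=KN^{-q}\log^2N$ be the bound given there. Grafts whose sets~$S_e$
are nested lie on one path, and so, on~$E$, have total weight at
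most~$\delta$. Call $e$ \emph{heavy} if the grafts $\tilde e\in\mathcal F$
with $S_{\tilde e}\subseteq S_e$ have total weight greater than $W/(2k)$.
The minimal sets~$S_e$ of heavy grafts are disjoint, so there are at most
$2k$ of them. The sets containing any one of these are nested. Hence the
heavy grafts have total weight at most $2k\delta$. If $e$ is not heavy, then
the grafts whose sets meet~$S_e$ have total weight at most $W/(2k)+\delta$.
So, when $e_1,\dots,e_k$ are chosen in turn from among the grafts that are
not heavy, the weight available at each step is at least $W/2-3k\delta$.
Thus
\begin{equation}\label{below}
\Sigma_k\ge(W/2-3k\delta)_+^k\qquad\text{on }E .
\end{equation}

For the upper bound, take a $k$-tuple that contributes to~$\Sigma_k$. Let
$e_i$ have stock~$A_i$, scion~$B_i$ of size~$j_i$, and connecting vertices
$v_1^i,\dots,v_4^i$. The $y$-hinges are disjoint edges, and $v_1^i$ is not
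an end of any of them. Since $v_3^i\notin S_{e_l}$ for $l\ne i$, neither
$v_1^i$ nor~$v_2^i$ lies in any of the~$S_{e_l}$. Delete all the~$S_{e_i}$,
and then the vertices~$v_2^i$, which have become leaves. What remains is an
animal~$G_0$ of size $N-\sum_i(j_i+\kappa-1)$; we allow size~$0$, with
$m_0:=1$. For each~$i$, it contains~$v_1^i$, and its other vertices belong
to~$A_i$. In particular,
\begin{equation}\label{mono}
\omega(e_i)\le1/D(G_0,B_i).
\end{equation}

We now count the ways of recovering $(G,e_1,\dots,e_k)$ from~$G_0$ and the
shapes of the~$B_i$. The set $\pi_fB_i$ comes within distance~$3$ of
$\pi_fG_0$, and so has at most $7^dD(G_0,B_i)$ possible positions. The
position of~$B_i$ in direction~$x$ is then determined, as the largest for
which $\dist(pG_0,pB_i)\le3$. This is because $pv_1^i$ is at distance~$3$
from~$pB_i$, whereas any further translation puts $pB_i$ at distance at
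least~$5$ from~$pA_i$, by~\eqref{contact}, and hence at least~$4$
from~$pG_0$. Next, $v_1^i$ is determined, as the only vertex of~$G_0$ whose
projection is within distance~$3$ of~$pB_i$. Finally, there are at most
$(2d)^3$ choices for $z_2,z_3,z_4$, and these fix the remaining connecting
vertices and the height of~$B_i$.

There are thus at most $K^k\prod_iD(G_0,B_i)$ possibilities. Using
\eqref{mono}, and then $m_l\le\rho^{-l}$ and $\rho<1$, we obtain
\begin{equation}\label{above}
\begin{split}
m_N\,\ex_N\Sigma_k
&\le K^k\sum_{M\le j_1,\dots,j_k\le n/2}
 m_{N-\sum_i(j_i+\kappa-1)}\prod_{i=1}^km_{j_i}\\
&\le K^k\rho^{-N}\Bigl(\sum_{j\ge M}u_j\Bigr)^k,
\end{split}
\end{equation}
where $m_l:=0$ for $l<0$, and where $K$ does not depend on~$k$.

Take $k:=\lceil\log^2N\rceil$. Then $u_N^{-1/k}\le K$ by Lemma~\ref{lower},
so that \eqref{above} and Theorem~\ref{conv} give
$(\ex_N\Sigma_k)^{1/k}\le KM^{-q}$. Outside~$E$, we use the bound $W\le N$.
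By \eqref{below} and Jensen's inequality,
\[
\ex_NW\le6k\delta+2(\ex_N\Sigma_k)^{1/k}+KN^{-1},
\]
and \eqref{goal} follows.

For fixed~$M$, the terms of $\sum_{j=1}^{n-1}u_ju_{n-j}/u_n$ with $j<M$ or
$j>n-M$ have sum tending to $2\sum_{j<M}u_j$, by~\eqref{ratio}. Letting
first $n$ and then~$M$ tend to infinity proves the last assertion. \qed

\subsection{Proofs of Theorem~\ref{giant} and Corollary~\ref{cor}}

The remaining steps are standard; compare Bell, Bender, Cameron \&
Richmond~(2000) and Stufler~(2018, 2020). Write
$\hat u(s):=\sum_{j\ge1}u_js^j$. We use Theorem~1 of Chover, Ney \&
Wainger~(1973), in the following form. If the positive summable
sequence~$(u_j)$ is subexponential, and if $\psi$ is analytic in a domain
containing $\{\hat u(s):|s|\le1\}$, then
\begin{equation}\label{CNW}
\lim_{n\to\infty}u_n^{-1}[s^n]\,\psi(\hat u(s))=\psi'(U).
\end{equation}

By Theorem~\ref{conv}, $\sum_j\ex Z_j<\infty$, so that
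$T:=\sum_{j\ge1}jZ_j$ is a.s.\ finite. In each case in~\eqref{Z}, we can
write
\[
\ex s^T=\exp\{\phi(\hat u(s)-U)\}\,H(s).
\]
Here $H=1$ in the Poisson case, and otherwise
\[
\log H(s)=\sum_{k\ge2}\frac{(\pm1)^{k-1}}{k}\sum_{j\ge1}m_j\rho^{jk}(s^{jk}-1),
\]
with the plus sign for multisets and the minus sign for sets. Thus $H(1)=1$,
and $H$ is analytic in $|s|<\rho^{-1/2}$, so that its coefficients decay
geometrically. From \eqref{CNW}, \eqref{ratio} and dominated convergence, it
follows that $\pr[T=n]\sim\phi u_n$. The same is true of $\pr[T_n=n]$,
because $\pr[T=n]=\pr[T_n=n]\prod_{j>n}\pr[Z_j=0]$.

Let $\zeta$ be a sequence of non-negative integers with
$t:=\sum_jj\zeta_j<\infty$. For $n>2t$, let $\zeta^{(n)}$ be the spectrum
formed by adding to~$\zeta$ one component of size $n-t$. In all three cases,
$\pr[Z_j=1]/\pr[Z_j=0]=\phi u_j$. Hence \eqref{CR} and~\eqref{ratio} give
\[
\pr[C^{(n)}=\zeta^{(n)}]=\pr[Z=\zeta]\,\frac{\phi u_{n-t}}{\pr[T=n]}
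\to\pr[Z=\zeta].
\]
We also have $Q_n\{\zeta^{(n)}\}\ge\pr[Z=\zeta]$. Since the probabilities
$\pr[Z=\zeta]$ sum to~$1$, this proves Theorem~\ref{giant}, and parts (a)
and~(b) of the corollary follow from it.

For~(c), every animal is in a unique way a concatenation of animals that are
not themselves concatenations; this is the renewal structure of Rands \&
Welsh~(1981). If there are $m_j^*$ such animals of size~$j$, then
$m_j^*\le m_j$, and
\[
\{1+\hat u(s)\}\Bigl\{1-\sum_{j\ge1}m_j^*\rho^js^j\Bigr\}=1,\qquad|s|\le1 .
\]
In particular, $\hat u(s)\ne-1$ in the closed unit disc. We can therefore
apply~\eqref{CNW} with $\psi(t)=t/(1+t)$, to obtain
$m_n^*/m_n\to(1+U)^{-2}$. \qed

\end{document}
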